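\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\p}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\LM}{\operatorname{LM}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Miy}{\mathfrak M}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[An exotic involution that dissolves]{Gluck twists, roll-spun knots, and an exotic involution that dissolves in non-spin $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

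\begin{document}

\begin{abstract}
We construct a smooth involution of the standard $4$-sphere which is not smoothly isotopic to the identity, but becomes so when transplanted into any closed oriented $4$-manifold whose universal cover is not spin. In particular, a single blow-up of either orientation kills it. The involution is obtained from a linear one by an equivariant Gluck twist on the roll-spun figure-eight knot. It follows that a fiberwise Gluck twist can turn the trivial $S^4$-bundle over the circle into a non-trivial one, and that the space of smooth spheres isotopic to a line in $\CP$ is not simply connected.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
We construct an exotic diffeomorphism of the $4$-sphere that stops being exotic after a connected sum with any simply connected non-spin $4$-manifold. Here \emph{exotic} means isotopic to the identity through homeomorphisms but not through diffeomorphisms. The $4$-sphere has a special place in the study of such maps, because its mapping classes can be transplanted anywhere. Let $\Gamma$ be the group of isotopy classes of diffeomorphisms of $D^4$ that are the identity near the boundary. For a closed connected oriented smooth $4$-manifold $X$, extension by the identity defines a homomorphism
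\[
\iota_X:\Gamma\longrightarrow\pi_0\Diff^+(X),
\]
which is an isomorphism for $X=S^4$. The problem is to decide which classes survive in which manifolds.

Kang, Park, and Taniguchi~\cite{KPT} recently proved that a homomorphism $\LM:\Gamma\to\Z/2$, derived from the families Bauer--Furuta invariant of Lin and Mukherjee~\cite{LM}, is non-zero. Their example is the covering involution $\tau_{CS}$ of the double cover of $S^4$ branched along a Cappell--Shaneson knot. They showed that it survives in every homotopy $4$-sphere and every homotopy $K3$ surface. They asked whether $\CP$ has an exotic diffeomorphism, and how many copies of $S^2\times S^2$, or of $\CP\#\CPb$, are needed to kill their involution~\cite[Questions 1.8 and 1.9]{KPT}. The stable isotopy theorem~\cite{Kreck,Quinn,GGHKP} says that some number of copies suffices, but it gives no bound. To our knowledge, no bound was known for any class with $\LM\ne0$, and it was not known whether $\iota_{\CP}$ is injective.

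Our construction starts with the rotation of $S^4$ by the angle $\pi$ about an unknotted $2$-sphere. Since the figure-eight knot has period two, its roll spin can be placed so that this rotation preserves it. A Gluck twist along the roll spin gives a new involution $\tau$, again on the standard $4$-sphere. Surgery on the branch knot of $\tau$ produces a homology $S^1\times S^3$, which we identify with the mapping torus of an involution of the Brieskorn sphere $\Sigma(2,3,7)$. This determines $\LM(\tau)$. On the other hand, a $2$-sphere on which $w_2$ is non-zero lets us undo the Gluck twist away from the support of the mapping class. Writing $[\tau]\in\Gamma$ for the class of $\tau$, we obtain the following.

\begin{thm}\label{T:main}
There is a smooth $2$-knot $F\subset S^4$ whose double branched cover is diffeomorphic to $S^4$, and whose covering involution $\tau$ has the following properties.
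\begin{enumerate}
\item $\LM[\tau]=1$. In particular, $\tau$ is exotic.
\item $\iota_X[\tau]$ is trivial for every closed connected oriented smooth $4$-manifold $X$ whose universal cover is not spin.
\end{enumerate}
\end{thm}

Thus $\iota_X$ fails to be injective for every simply connected non-spin $X$, whatever its smooth structure. The least number of copies of $\CP\#\CPb$ needed to kill $\tau$ is exactly one, and either summand alone is enough. Moreover, $\LM$ does not factor through $\iota_{\CP}$, so the condition $\LM\ne0$ cannot by itself produce an exotic diffeomorphism of $\CP$.

We stress that this answers the $\CP\#\CPb$ part of the stabilization question for $\tau$, and not for $\tau_{CS}$. Both are covering involutions with $\LM=1$, but we do not know whether they are isotopic. We prove nothing about stabilization by $S^2\times S^2$, and we do not decide whether $\CP$ has exotic diffeomorphisms.

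Two classical questions ask whether every Gluck twist of $S^4$ is standard~\cite{Gluck}, and whether a sphere in $\CP$ that meets a line once transversely is standard~\cite{Melvin}. Our construction shows that the corresponding statements for one-parameter families are false.

\begin{thm}\label{T:families}
\begin{enumerate}
\item There is a loop of embeddings $S^2\times D^2\to S^4$ along which the fiberwise Gluck twist of $S^4\times S^1$ is a smoothly non-trivial bundle over $S^1$ with fiber the standard $S^4$.
\item The fundamental group of the space of smooth oriented $2$-spheres in $\CP$ that are isotopic to a complex line maps onto $\Z/2$.
\end{enumerate}
\end{thm}

Exotic diffeomorphisms of closed $4$-manifolds were first found by Ruberman~\cite{Ruberman}. Auckly, Kim, Melvin, and Ruberman~\cite{AKMR} gave examples that are killed by one copy of $S^2\times S^2$. The Dehn twist on $K3\#K3$, shown to be exotic by Kronheimer and Mrowka~\cite{KM}, survives one such stabilization by a theorem of Lin~\cite{Lin}, although a blow-up kills it; see Giansiracusa~\cite{Giansiracusa}. Gabai, Gay, and Hartman~\cite{GGH} have announced an exotic diffeomorphism of $S^4$ of a different kind, on which $\LM$ vanishes~\cite{KPT}. That a Gluck twist of a single manifold can be undone in the presence of an odd sphere is due to Melvin~\cite{Melvin} for $\CP$, and to Akbulut and Yasui~\cite{AY} in general. Regluing a neighborhood of two spheres that meet twice is a technique of Gordon~\cite{Gordon}, Montesinos~\cite{Montesinos}, and Plotnick~\cite{Plotnick}, and the combination of rolling with a periodic symmetry goes back to Fox and Litherland; see~\cite{Litherland}. Hughes, Kim, and Miller~\cite{HKM} have studied branched covers of twist-roll spun knots. All the gauge theory that we use is quoted from~\cite{KPT,Miyazawa,MPT}, and the fact that our Gluck twist is diffeomorphic to $S^4$ is a theorem of Naylor and Schwartz~\cite{NS}.

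The paper is organized as follows. In Section~\ref{S:gluck}, we compare the mapping classes of two involutions that differ by a Gluck twist. In Section~\ref{S:involution}, we associate such a pair to any knot of period two and determine the surgery on the resulting branch knot. Section~\ref{S:invariant} specializes to the figure-eight knot and proves Theorem~\ref{T:main}. Theorem~\ref{T:families} is proved in Section~\ref{S:families}, and Section~\ref{S:examples} gives consequences for $K3$ surfaces and for positive scalar curvature. From now on, manifolds, maps, and isotopies are smooth unless we say otherwise.

\section{Gluck twists}\label{S:gluck}
Throughout this section, $X$ is a closed connected oriented $4$-manifold. We will show that, if the universal cover of $X$ is not spin, then $\iota_X$ does not see the effect of an equivariant Gluck twist.

\subsection{Mapping classes of the disc}
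Any two orientation preserving embeddings $D^4\to X$ are ambiently isotopic. Hence $\iota_X$ does not depend on the choice of disc, and it is natural with respect to orientation preserving diffeomorphisms $X\to X'$. Restriction to a hemisphere fibers $\Diff^+(S^4)$ over a space of embeddings of $D^4$, and the subgroup $SO(5)$ maps to that space by a homotopy equivalence. Therefore $\iota_{S^4}$ is an isomorphism.

If $\Sigma$ is an oriented manifold diffeomorphic to $S^4$ and $\sigma\in\Diff^+(\Sigma)$, we write $[\sigma]\in\Gamma$ for the preimage under $\iota_\Sigma$ of its isotopy class. By the Alexander trick, $\sigma$ is exotic exactly when $[\sigma]$ is non-trivial.

Suppose that $\sigma$ is the identity near the ball used to form $\Sigma\#X$. The complement of that ball in $\Sigma$ is a disc containing the support of $\sigma$, so
\begin{equation}\label{E:sum}
\sigma\,\#\id_X\quad\text{represents}\quad\iota_{\Sigma\#X}[\sigma].
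\end{equation}

\subsection{The Gluck map}
Write $S^2=\C\cup\{\infty\}$, let $D^2\subset\C$ be the unit disc, and define
\[
g:S^2\times S^1\to S^2\times S^1,\qquad g(w,z)=(zw,z).
\]
Let $R$ be a $2$-sphere with tubular neighborhood $S^2\times D^2$ in an oriented $4$-manifold $\Sigma_0$, and let $C$ be its exterior. The \emph{Gluck twist} of $\Sigma_0$ along $R$ is
\[
\Sigma_1=C\cup_g(S^2\times D^2),
\]
where a boundary point $y$ of the second piece is identified with $g(y)\in\p C$. We orient $\Sigma_0$ and $\Sigma_1$ so that their orientations agree on $C$. The following lemma is the fact behind the results of~\cite{Melvin,AY} mentioned above.

\begin{lemma}\label{L:extend}
If the universal cover of $X$ is not spin, then $g$ extends to a diffeomorphism of $(S^2\times D^2)\#X$.
\end{lemma}

\begin{proof}
The standard decomposition of $S^4$ gives
\[
X\;\cong\;S^4\#X\;=\;(D^3\times S^1)\,\cup\,\big((S^2\times D^2)\#X\big).
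\]
Let $e:D^3\times S^1\to X$ be the inclusion and $\gamma$ its core circle. The map $g$ is given by an essential loop in $SO(3)$. It therefore extends over $D^3\times S^1$, and $e$ and $e\circ g$ represent the two normal framings of $\gamma$.

By the Hurewicz theorem, there is a map $S:S^2\to X$ with $w_2(X)[S]\ne0$. Dragging a short arc of $\gamma$ across $S$ gives a homotopy from $\gamma$ to itself whose track $T^2\to X$ is homologous to $S$. By general position in dimension four, we may take this homotopy to be an isotopy. Carry a normal framing along it. Together with the tangent vector of the circle, this trivializes the pullback of $TX$ to the torus cut open along $\gamma$. The initial and final framings thus differ by the element $w_2(X)[S]\ne0$ of $\pi_1SO(3)=\pi_1SO(4)=\Z/2$.

It follows that $e$ and $e\circ g$ are isotopic. Isotopy extension gives a diffeomorphism $\Phi$ of $X$ with $\Phi\circ e=e\circ g$. Its restriction to $(S^2\times D^2)\#X$ extends $g$.
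\end{proof}

\begin{proposition}\label{P:exterior}
Suppose that both $\Sigma_0$ and $\Sigma_1$ are diffeomorphic to $S^4$. Let $\psi$ be a diffeomorphism of $C$ that is the identity near $\p C$, and let $\psi_i$ be its extension by the identity to $\Sigma_i$. If the universal cover of $X$ is not spin, then $\iota_X[\psi_0]=\iota_X[\psi_1]$.
\end{proposition}

\begin{proof}
Form each $\Sigma_i\#X$ using a ball in the interior of the piece $S^2\times D^2$. By Lemma~\ref{L:extend}, the identity map of $C$ extends to an orientation preserving diffeomorphism $\Sigma_1\#X\to\Sigma_0\#X$. This diffeomorphism conjugates $\psi_1\#\id_X$ to $\psi_0\#\id_X$, since both are equal to $\psi$ on $C$ and to the identity elsewhere. By~\eqref{E:sum} and naturality, $\iota_{\Sigma_0\#X}[\psi_1]=\iota_{\Sigma_0\#X}[\psi_0]$. Finally, $\Sigma_0\#X\cong X$.
\end{proof}

\subsection{Equivariant twists}\label{S:equivariant}
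Let $\sigma_0$ be an involution of $\Sigma_0$ whose fixed point set is a $2$-sphere. We say that $R$ is \emph{adapted} to $\sigma_0$ if its neighborhood $S^2\times D^2$ is invariant and
\[
\sigma_0(w,z)=(-w,z)
\]
on it. This map commutes with $g$, so there is an involution $\sigma_1$ of $\Sigma_1$ which is equal to $\sigma_0$ on $C$ and is given by the same formula on $S^2\times D^2$. Its fixed point set is again a $2$-sphere, because $g$ is the identity on $\{0,\infty\}\times S^1$. The quotients $\Sigma_i/\sigma_i$ are smooth manifolds, over which the $\Sigma_i$ are double branched covers.

\begin{proposition}\label{P:equivariant}
Let $R$ be adapted to $\sigma_0$.
\begin{enumerate}
\item The manifolds $\Sigma_0/\sigma_0$ and $\Sigma_1/\sigma_1$ are diffeomorphic.
\item If both $\Sigma_0$ and $\Sigma_1$ are diffeomorphic to $S^4$, and the universal cover of $X$ is not spin, then $\iota_X[\sigma_0]=\iota_X[\sigma_1]$.
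\end{enumerate}
\end{proposition}

\begin{proof}
The quotient of $S^2\times D^2$ is again $S^2\times D^2$, with coordinates $(w^2,z)$. In these coordinates $g$ descends to $g^2$. The latter is given by a null-homotopic loop in $SO(3)$, so it extends over $S^2\times D^2$. This proves (1).

For (2), use an invariant collar of $\p C$ to extend the coordinates $(w,z)$ to $|z|\le2$, with $\sigma_0$ still given by the same formula. Choose a function $\chi$ on $[0,2]$ that is equal to $1$ on $[0,3/2]$ and to $0$ near $2$, and set
\[
b_s(w,z)=\big(e^{\pi is\chi(|z|)}\,w,\;z\big),\qquad 0\le s\le1.
\]
These maps commute with $g$. Extended by the identity, they define an isotopy starting at the identity on each of $\Sigma_0$ and $\Sigma_1$. The diffeomorphisms $b_1^{-1}\sigma_0$ and $b_1^{-1}\sigma_1$ are the identity where $|z|\le3/2$, and they have the same restriction $\psi$ to $C$. Thus $[\sigma_i]=[\psi_i]$, and Proposition~\ref{P:exterior} applies.
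\end{proof}

\section{The involution}\label{S:involution}
In this section, we show that the roll spin of a knot of period two is adapted to a linear involution of $S^4$. We then describe the branch knot of the twisted involution.

\subsection{Periodic knots}\label{S:periodic}
Let $h_s$, $s\in\R/\Z$, be the rotation of $S^3$ by the angle $2\pi s$ about a great circle $A$, and put $h=h_{1/2}$. Let $k$ be an $h$-invariant knot disjoint from $A$. Denote by $\bar k$ and $\bar A$ the images of $k$ and $A$ in $S^3/h\cong S^3$.

Lifting a tubular neighborhood of $\bar k$ with its Seifert framing, we obtain coordinates $(u,z)\in\R/\Z\times D^2$ on a neighborhood of $k$ in which
\[h(u,z)=(u+1/2,\,z).
\]
Let $E$ be the exterior of $k$, and write $z=e^{2\pi i\theta}$ on $\p E$. The meridional coordinate $\theta$ extends to a circle valued function on the exterior of $\bar k$. Pulling it back gives a function
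\begin{equation}\label{E:phi}
\phi:E\to\R/\Z,\qquad\phi\circ h=\phi,\qquad\phi|_{\p E}=\theta.
\end{equation}
In particular, the $u$-circles in $\p E$ are preferred longitudes of $k$.

Let $Y$ be the homology sphere obtained by attaching $\R/\Z\times D^2$ to $E$ by the map
\begin{equation}\label{E:Y}
(u,\theta)\longmapsto(u+\theta,\,\theta).
\end{equation}
It is the $(\pm1)$-surgery on $k$, with sign depending on orientation conventions. The map~\eqref{E:Y} commutes with $u\mapsto u+1/2$, so $h|_E$ extends to an involution $h_Y$ of $Y$. The fixed point set of $h_Y$ is $A$.

\subsection{A linear involution}
Let $V=S^3\times\R/\Z$, with the free involution
\[
\hat h(x,t)=(h(x),\,t+1/2).
\]
Write $V=W\cup N$, where $W=E\times\R/\Z$ and $N$ is the neighborhood of the torus $k\times\R/\Z$ with coordinates $(u,z,t)$. Replacing $u$ by $v=u-t$, we have
\[
N=H\times\R/\Z,\qquad\hat h(v,z,t)=(v,z,\,t+1/2),
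\]
where $H$ is the solid torus with coordinates $(v,z)$.

We will do surgery on the invariant circle $\gamma=\{v=0,\ z=0\}$. Fix a small $\ep>0$, and let $B\subset H$ be the ball $v^2+|z|^2\le\ep^2$. Choose a function $\varrho:H\to\R$ that is equal to $v^2+|z|^2-\ep^2$ near $B$, is positive outside $B$, and is equal to $1$ near $\p H$. Define
\[
P=\{\,(v,z,\zeta)\in H\times\C\;:\;|\zeta|^2=\varrho(v,z)\,\}.
\]
With $t=(\arg\zeta)/2\pi$, this manifold is the result of replacing $B\times\R/\Z\subset N$ by $\p B\times D^2$. In particular, $\p P=\p N$. Set
\[
\Sigma_0=W\cup P,
\]
and let $\sigma_0$ be the involution that is $\hat h$ on $W$ and $\zeta\mapsto-\zeta$ on $P$. Its fixed point set is the sphere $U=\{\zeta=0\}$, and surgery on $U$ turns $P$ back into $N$.

\begin{lemma}\label{L:linear}
The pair $(\Sigma_0,\sigma_0)$ is equivariantly diffeomorphic to the unit sphere in $\R^3\times\C$ with the involution $(x,\zeta)\mapsto(x,-\zeta)$.
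\end{lemma}

\begin{proof}
Let $k(t)$ be the point of $k$ with $u=t$, so that $\gamma$ consists of the points $(k(t),t)$. The loop $q(t)=h_{-t}(k(t))$ has period $1/2$. Using the group structure of $S^3$, define a diffeomorphism of $V$ by
\[
(x,t)\longmapsto\big(q(t)^{-1}\cdot h_{-t}(x),\;t\big).
\]
It conjugates $\hat h$ to $(x,t)\mapsto(x,t+1/2)$ and takes $\gamma$ to $\{1\}\times\R/\Z$.

Now apply the uniqueness of tubular neighborhoods in the quotient. After an equivariant isotopy, $B\times\R/\Z$ is mapped onto the product of a hemisphere with $\R/\Z$ by a loop of orthogonal maps of period $1/2$. Such a loop extends over the opposite hemisphere. Hence $\Sigma_0$ is equivariantly diffeomorphic to $(D^3\times S^1)\cup(S^2\times D^2)$ with the involution $\id\times(-1)$.
\end{proof}

\subsection{The roll-spun knot}
The subset $R=\{z=0\}$ of $P$ is a $2$-sphere that meets $U$ in two points. The circle acts on $P$ by rotating $\zeta$, and it rotates $R$ about these two points. The invariant function $z:P\to D^2$ is a proper submersion over $|z|<\ep$. Trivializing it equivariantly, we identify
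\[
\nu R=\{\,|z|\le\ep/2\,\}\subset P
\]
with $S^2\times D^2$ in such a way that the second coordinate is $2z/\ep$ and the circle acts by rotating $w$. Thus $R$ is adapted to $\sigma_0$. From now on, $(\Sigma_1,\sigma_1)$ denotes the resulting equivariant Gluck twist.

We recall the definition of a roll spin~\cite{Litherland}. Removing from $(S^3,k)$ a small ball centered on $k$ leaves a pair $(D^3,\kappa)$. A diffeomorphism of this pair that fixes the boundary determines a $2$-knot, namely the union of its mapping torus with $(\p D^3,\p\kappa)\times D^2$. The \emph{$n$-roll spin} corresponds to the diffeomorphism supported in a collar of $\p E$ that turns the parallel tori $n$ times in the direction of the preferred longitude. Turning them $m$ times in the direction of the meridian as well gives the \emph{$m$-twist $n$-roll spin}.

\begin{lemma}\label{L:roll}
The knot $R\subset\Sigma_0$ is the $(\pm1)$-roll spin of $k$.
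\end{lemma}

\begin{proof}
The complement of $\Int B\times\R/\Z$ in $V$ fibers over $\R/\Z$. Its fiber over $t$ is the complement in $S^3$ of the ball $(u-t)^2+|z|^2<\ep^2$, and $R$ meets this fiber in the remaining arc of $k$. Trivialize this bundle of pairs over $0\le t\le1$ by the isotopy of $S^3$ that is $(u,z)\mapsto(u+t,z)$ on the neighborhood of $k$ and is tapered to the identity across a collar of $\p E$. At $t=1$, this isotopy is the identity outside the collar and makes one longitudinal turn inside it. The rest of $(\Sigma_0,R)$ is the product of $D^2$ with $\p B$ and its two poles.
\end{proof}

\subsection{The branch knot}
By Lemma~\ref{L:linear} and Proposition~\ref{P:equivariant}(1), the quotient $\Sigma_1/\sigma_1$ is diffeomorphic to $S^4$. Let $F\subset S^4$ be the branch knot. For any $2$-knot $J$, we denote by $X(J)$ the homology $S^1\times S^3$ obtained by surgery on $J$.

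\begin{proposition}\label{P:surgery}
The manifold $X(F)$ is diffeomorphic to the mapping torus of $h_Y:Y\to Y$.
\end{proposition}

\begin{proof}
We first move the twist from $\p\nu R$ out to $\p P$. The formula
\[
G(v,z,\zeta)=\big(v,\,z,\,(z/|z|)\,\zeta\big)
\]
defines a diffeomorphism of $P\setminus\Int\nu R$ which commutes with $\sigma_0$ and restricts to $g$ on $\p\nu R$. Let $W\cup_GP$ be obtained by identifying $y\in\p P$ with $G(y)\in\p W$. The identity on $W$, the map $G$ on $P\setminus\Int\nu R$, and the identity on $\nu R$ fit together into an equivariant diffeomorphism
\[
W\cup_GP\;\longrightarrow\;\Sigma_1.
\]
The fixed sphere of the left-hand side is $U\subset P$. Surgery on its image in the quotient therefore gives
\[
X(F)\;\cong\;(W\cup_GN)\big/\,\hat h.
\]

On $\p N$, the map $G$ keeps $v$ and $\theta$ fixed and adds $\theta$ to $t$. Since $u=v+t$, it is given in the coordinates $(u,\theta,t)$ by
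\[
G(u,\theta,t)=(u+\theta,\;\theta,\;t+\theta).
\]
Define a diffeomorphism of $W$ by $\Psi(x,t)=(x,\,t-\phi(x))$. By~\eqref{E:phi}, it commutes with $\hat h$, and
\[
(\Psi\circ G)(u,\theta,t)=(u+\theta,\;\theta,\;t).
\]
This is the product of~\eqref{E:Y} with the identity map of $\R/\Z$. Hence $\Psi$ and the identity map of $N$ identify $W\cup_GN$ with $Y\times\R/\Z$, and they identify $\hat h$ with the involution $(y,t)\mapsto(h_Y(y),\,t+1/2)$. The quotient by this involution is the mapping torus of $h_Y$.
\end{proof}

\section{The invariant}\label{S:invariant}
We now take $k$ to be the figure-eight knot, calculate $\LM[\sigma_1]$, and prove Theorem~\ref{T:main}.

\subsection{Quoted results}\label{S:quoted}
Miyazawa~\cite{Miyazawa} associated to a $2$-knot $J$ in the oriented $4$-sphere a positive odd integer $\Miy(J)$. It is the absolute value of the degree of the real Bauer--Furuta map of the double branched cover. We will use only the following three facts about it.

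\begin{theorem}[Kang--Park--Taniguchi {\cite[Theorem 1.6]{KPT}}]\label{T:KPT}
Let $J\subset S^4$ be a $2$-knot whose double branched cover is diffeomorphic to $S^4$, and let $\tau_J$ be the covering involution. Then the homomorphism $\LM:\Gamma\to\Z/2$ satisfies
\[
\LM[\tau_J]\equiv\frac{\Miy(J)^2-1}{8}\pmod2.
\]
\end{theorem}

\begin{theorem}[Miyazawa--Park--Taniguchi {\cite[Proposition 7.3]{MPT}}]\label{T:MPT}
For a $2$-knot $J\subset S^4$, the integer $\Miy(J)$ is the absolute value of the degree of the real Bauer--Furuta map of the connected double cover of $X(J)$. In particular, it depends only on the oriented diffeomorphism type of $X(J)$.
\end{theorem}

\begin{theorem}[Miyazawa~\cite{Miyazawa}]\label{T:Miyazawa}
If $J$ is the $m$-twist $n$-roll spin of the pretzel knot $P(-2,3,7)$ and $m+2n\equiv2\pmod4$, then $\Miy(J)=3$.
\end{theorem}

We need the last theorem only for $m=2$ and $n=0$. We also need two topological results.

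\begin{theorem}[Zeeman~\cite{Zeeman}]\label{T:Zeeman}
The $2$-twist spin $J$ of a knot $K\subset S^3$ is fibered. Its closed fiber is the double branched cover of $K$, and its monodromy is the covering involution. In particular, $X(J)$ is the mapping torus of that involution.
\end{theorem}

\begin{theorem}[Naylor--Schwartz~\cite{NS}]\label{T:NS}
If a knot has unknotting number one, then the Gluck twist of $S^4$ along its $m$-twist $n$-roll spin is diffeomorphic to $S^4$ for all integers $m$ and $n$.
\end{theorem}

\subsection{The figure-eight knot}
Let $a_1$ and $a_2$ be the standard generators of the braid group on three strands. The figure-eight knot $k$ is the closure of $(a_1a_2^{-1})^2$. Taking $A$ to be the braid axis places us in the setting of Section~\ref{S:periodic}. The quotient knot $\bar k$ is the closure of $a_1a_2^{-1}$, which is unknotted.

\begin{lemma}\label{L:pretzel}
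Up to orientation, $Y$ is the double cover of $S^3$ branched along $P(-2,3,7)$, and $h_Y$ is its covering involution.
\end{lemma}

\begin{proof}
The longitudinal coordinate of $\bar k$ is $2u$. By~\eqref{E:Y}, the quotient $Y/h_Y$ is therefore the $(\pm1/2)$-surgery on $\bar k$. Since $\bar k$ is unknotted, this is $S^3$. The branch knot $K$ is obtained from $\bar A$ by inserting two full twists in the strands that pass through $\bar k$; see~\cite[Chapter 9]{Rolfsen}.

The closure of $a_1a_2^{-1}$ together with its axis is the two-bridge link $6^2_2$; see~\cite[Section 11]{McMullen}. The components of a two-bridge link can be interchanged by an isotopy. Hence $\bar A$ is in turn the closure of $a_1a_2^{-1}$ with axis $\bar k$, and $K$ is the closure of
\[
a_1a_2^{-1}\,(a_1a_2)^{\pm6}.
\]
The full twist $(a_1a_2)^3$ is central, and $a_1a_2^{-1}$ is conjugate to its mirror image $a_1^{-1}a_2$. The two signs thus give mirror image knots. For the positive sign,
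\[
a_1a_2^{-1}(a_1a_2)^6=a_1(a_1a_2)^6a_2^{-1}=a_1(a_1a_2)^5a_1,
\]
which is conjugate to $(a_1a_2)^5a_1^2$. This is the usual presentation of $P(-2,3,7)$ as the $(3,5)$ torus knot with an extra full twist on two strands.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
The figure-eight knot has unknotting number one. By Lemma~\ref{L:roll} and Theorem~\ref{T:NS}, the manifold $\Sigma_1$ is diffeomorphic to $S^4$. It is the double branched cover of $F\subset S^4$, with covering involution $\tau=\sigma_1$.

Let $J$ be the $2$-twist spin of $P(-2,3,7)$. Proposition~\ref{P:surgery}, Lemma~\ref{L:pretzel}, and Theorem~\ref{T:Zeeman} give a diffeomorphism $X(F)\cong X(J)$. No orientation of $\Sigma_1$ has been fixed so far; choose the one for which this diffeomorphism preserves orientation. Theorems~\ref{T:MPT} and~\ref{T:Miyazawa} then give
\[
\Miy(F)=\Miy(J)=3,
\]
so $\LM[\tau]=1$ by Theorem~\ref{T:KPT}. This proves (1).

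By Lemma~\ref{L:linear}, the involution $\sigma_0$ belongs to a circle action, so $[\sigma_0]$ is trivial. If the universal cover of $X$ is not spin, then $\iota_X[\tau]=\iota_X[\sigma_0]$ by Proposition~\ref{P:equivariant}(2). This proves (2).\qed

\begin{corollary}\label{C:split}
The group $\Gamma$ is the direct product of $\ker\LM$ and the subgroup of order two generated by $[\tau]$. If the universal cover of $X$ is not spin, then $\iota_X(\Gamma)=\iota_X(\ker\LM)$.
\end{corollary}

\begin{proof}
Any two classes in $\Gamma$ have representatives with disjoint supports, so $\Gamma$ is abelian. Since $\tau^2=\id$ and $\LM[\tau]=1$, the class $[\tau]$ splits $\LM$. The second assertion follows from Theorem~\ref{T:main}(2).
\end{proof}

\section{One-parameter families}\label{S:families}
In this section, we deduce the two parts of Theorem~\ref{T:families}.

\subsection{Fiberwise Gluck twists}
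Use Lemma~\ref{L:linear} to identify $\Sigma_0$ with the unit sphere in $\R^3\times\C$, and let $e:S^2\times D^2\to S^4$ be the neighborhood of $R$. Put
\[
\rho_s(x,\zeta)=(x,e^{\pi is}\zeta)\quad\text{on }S^4,\qquad r_s(w,z)=(e^{\pi is}w,z)\quad\text{on }S^2\times D^2.
\]
Since $R$ is adapted to $\sigma_0=\rho_1$, we have $\rho_1\circ e=e\circ r_1$. The embeddings
\[
e_s=\rho_s\circ e\circ r_{-s}
\]
therefore have period one in $s$. Let $\mathcal B\to\R/\Z$ be the bundle whose fiber $\mathcal B_s$ is obtained from the exterior of $e_s$ by attaching $S^2\times D^2$ along $e_s\circ g$.

The maps $r_s$ commute with $g$, so $e_s\circ g\circ r_s=\rho_s\circ e\circ g$. Thus $\rho_s$ on the exterior and $r_s$ on $S^2\times D^2$ define a diffeomorphism $\Sigma_1\to\mathcal B_s$. These diffeomorphisms trivialize $\mathcal B$ over $[0,1]$. The one at $s=0$ is the identity, and the one at $s=1$ is $\tau$. Hence $\mathcal B$ has fiber $S^4$ and monodromy $\tau$, and it is non-trivial by Theorem~\ref{T:main}(1). This proves Theorem~\ref{T:families}(1).\qed

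\subsection{Spheres in the projective plane}
Let $L\subset\CP$ be a complex line, and let $\mathcal L$ be the space of oriented $2$-dimensional submanifolds isotopic to $L$. The group $U(2)$ acts on $\CP=\C^2\cup L$. Choose an invariant tubular neighborhood $\nu L$ whose exterior is a round $4$-disc, and let $\mathcal E$ be the component of the inclusion in the space of embeddings $\nu L\to\CP$. Restriction of diffeomorphisms to $\nu L$ is a fibration, which gives the exact sequence
\begin{equation}\label{E:exact}
\pi_1\Diff^+(\CP)\longrightarrow\pi_1\mathcal E\overset{\delta}{\longrightarrow}\Gamma\overset{\iota_{\CP}}{\longrightarrow}\pi_0\Diff^+(\CP).
\end{equation}
By Theorem~\ref{T:main}, the class $[\tau]$ lies in the image of $\delta$. Hence $\LM\circ\,\delta$ is onto.

Taking the image of $L$ defines a fibration $\mathcal E\to\mathcal L$. By the uniqueness of tubular neighborhoods, its fiber is homotopy equivalent to the group of unitary automorphisms of the normal bundle of $L$ that cover orientation preserving diffeomorphisms of $L$. This group is an extension of $\Diff^+(S^2)$ by the group of maps $S^2\to U(1)$. The former is homotopy equivalent to $SO(3)$ by Smale's theorem~\cite{Smale}, and the latter to $U(1)$. It follows that $U(2)$ maps to the fiber by a weak homotopy equivalence. Since $U(2)$ is connected, $\pi_1\mathcal L$ is the quotient of $\pi_1\mathcal E$ by the image of $\pi_1U(2)$.

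The group $U(2)$ acts on all of $\CP$, so $\delta$ vanishes on this image by~\eqref{E:exact}. Thus $\LM\circ\,\delta$ descends to a surjection $\pi_1\mathcal L\to\Z/2$. This proves Theorem~\ref{T:families}(2).\qed

\medskip
The complex lines form the dual projective plane, which is simply connected. A loop in $\mathcal L$ with non-zero image in $\Z/2$ therefore cannot be deformed to a loop of complex lines.

\section{Examples}\label{S:examples}
We conclude with two situations in which the condition $\LM=1$ detects a phenomenon that disappears after one blow-up.

\subsection{Homotopy spheres and $K3$ surfaces}
Let $Z$ be a homotopy $4$-sphere, or a homotopy $K3$ surface oriented to have signature $-16$. Kang, Park, and Taniguchi prove that $\iota_Z[\tau_{CS}]$ is non-trivial~\cite[Theorems 1.1 and 1.5]{KPT}. Their argument is a connected sum formula into which $\tau_{CS}$ enters only through the equality $\LM[\tau_{CS}]=1$, so it applies to $\tau$ as well. Thus $\iota_Z[\tau]$ is an exotic diffeomorphism of $Z$ supported in a ball. By Theorem~\ref{T:main}(2), its extensions to $Z\#\CP$ and to $Z\#\CPb$ are both isotopic to the identity.

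\subsection{Positive scalar curvature}
Represent $[\tau]$ by a diffeomorphism $f$ of $S^4$ supported in the northern hemisphere, and let $\mathbf g$ be the round metric. The invariant $\LM$ vanishes on any diffeomorphism whose mapping torus has a fiberwise metric of positive scalar curvature~\cite[Section 2]{KPT}. Hence $\mathbf g$ and $f^*\mathbf g$ cannot be joined by a path of positive scalar curvature metrics.

Now form the Gromov--Lawson connected sum~\cite{GL} of each of these metrics with the Fubini--Study metric, making the same choices near the south pole. The resulting metrics on $\CP$ differ by pullback along $f\#\id$. By Theorem~\ref{T:main}(2), this diffeomorphism is isotopic to the identity, so the two metrics are joined by a path of positive scalar curvature metrics.

\end{document}
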